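\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Frozen variables in random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that random $k$-SAT has a sharp freezing threshold $r_f$ for every sufficiently large $k$, and we determine it exactly. Below $r_f$, every variable of a typical solution can be changed by a sequence of single-variable moves through solutions. Above $r_f$, most variables cannot be changed even by moves of small linear size. We find the exact proportion of these variables at all densities up to an additive constant below the satisfiability threshold.

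Molloy and Restrepo found the freezing threshold for a family of symmetric models, using the planted model, and left $k$-SAT open. In place of planting, we determine the local limit of a uniformly random solution and show that this limit decides which variables are frozen. The method also shows that their models have no frozen variables at all below the threshold, as they conjectured.
\end{abstract}

\section{Introduction}

Well before a random constraint satisfaction problem (CSP) becomes unsatisfiable, its solutions are expected to break into clusters \cite{kmrsz}. At a somewhat higher density, the {\em freezing threshold}, the cluster of a typical solution acquires variables that have the same value throughout the cluster \cite{sem}. This threshold has been proposed as the point at which simple search algorithms stop working.

Molloy and Restrepo \cite{mr} determined it for a family of boolean models that includes $k$-NAE-SAT and hypergraph 2-colouring. Their proof passes through the planted model, and for that reason their constraints must be invariant under complementing all of the variables. This excludes $k$-SAT. There a random solution leans towards the majority sign of each variable, and the number of solutions is typically exponentially smaller than its mean. They ask for a method that reaches the exact threshold in such a model. We give one here, using their definition of freezing.

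\begin{definition}
A {\em $q$-path} is a sequence of solutions in which consecutive members differ on at most $q$ variables. A variable is {\em $q$-frozen} with respect to a solution $\sigma$ if its value is constant along every $q$-path that starts at $\sigma$.
\end{definition}

Let $F(n,M)$ be a formula on $n$ variables with $M$ independent clauses, each uniform among the clauses on $k$ distinct variables. We write w.h.p.\ for ``with probability tending to 1 as $n\to\infty$''. Put
\[ r^*=2^k\ln2-6,\qquad \alpha_k=\inf_{x>0}\frac{x}{(1-e^{-x})^{k-1}}=\ln k+\ln\ln k+1+o_k(1).\]
For comparison, the satisfiability threshold is $2^k\ln 2-\frac12(1+\ln2)+o_k(1)$ \cite{cp}. In Section~\ref{score} we define a function $\lambda(r)$ by an explicit recursion on a random tree, and we let $r_f$ be the density at which it becomes positive. We will see that
\[ r_f=\bigl(1+O(k\,0.6^k)\bigr)\frac{2^k\alpha_k}{k},\qquad \lambda(r)>0.95\ \text{ for } r_f<r\le r^*.\]

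\begin{theorem}\label{main}
There is a $k_0$ such that the following holds for all $k\ge k_0$. Fix $r>0$ and let $F=F(n,\lfloor rn\rfloor)$. For $r<r^*$, $F$ is w.h.p.\ satisfiable; let $\sigma$ be a uniformly random solution.
\begin{enumerate}
\item[(a)] If $r<r_f$, then w.h.p.\ no variable is $1$-frozen with respect to $\sigma$.
\item[(b)] If $r_f<r<r^*$, then there is a constant $\beta>0$ such that w.h.p.
\begin{enumerate}
\item[(i)] $\lambda(r)n+o(n)$ variables are $\beta n$-frozen with respect to $\sigma$;
\item[(ii)] $(1-\lambda(r))n+o(n)$ variables are not $1$-frozen with respect to $\sigma$.
\end{enumerate}
\item[(c)] If $r\ge r^*$, then w.h.p.\ at least $(1-2^{-k/2})n$ variables are $\frac{n}{5k}$-frozen with respect to each solution of $F$.
\end{enumerate}
\end{theorem}

So $r_f$ separates the frozen from the unfrozen densities throughout the satisfiable range. Part (c) is a routine first moment bound in the style of \cite{art}; the content of the theorem is in (a) and (b).

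Part (a) has no error term. The corresponding statement in \cite{mr}, Theorem~1.3(b), allows $o(n)$ frozen variables, and the authors conjecture that there are none. Our proof confirms this. In the next statement the terms and the constants $r_f(\Upsilon),r_p(\Upsilon)$ are those of \cite{mr}, and each constraint has $k$ distinct variables.

\begin{theorem}\label{sym}
Let $\Upsilon$ be a non-trivial, feasible, symmetric, balance-dominated and 1-essential CSP-model with $r_f(\Upsilon)<r_p(\Upsilon)$. At any density $r<r_f(\Upsilon)$, w.h.p.\ no variable is $1$-frozen with respect to a uniformly random solution.
\end{theorem}

\subsection{Related work}

The freezing threshold was studied by the cavity method in \cite{sem,mrs}, and our recursion is the one that this method suggests. Exact thresholds have been proved for graph colouring \cite{mol}, for the models of \cite{mr}, and for hypergraph colouring \cite{ag}. All three proofs use planting.

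For $k$-SAT, Achlioptas and Ricci-Tersenghi \cite{art} proved that frozen variables exist near the satisfiability threshold. Achlioptas and Coja-Oghlan \cite{ac} found rigid variables in typical solutions above $(1+o_k(1))2^k\ln k/k$, and this was refined in \cite{cpp}. The closest work to ours is by Wang, Yin, Yu and Zhang \cite[Theorem~1.3]{wyyz}, who confine the transition between the two densities
\[\frac{2^k}{k}\left(\ln k+\ln\ln k+1+\frac{\ln\ln k+1/2}{\ln k}\pm\frac{8(\ln\ln k)^2}{(\ln k)^2}\right).\]
Below the first, any variable can be changed by $O_k(\ln n)$ single flips. From the second up to $2^k(\ln2-1/\ln k)$, a $1-o_k(1)$ proportion of the variables are rigid. For fixed $k$ this leaves a window of width $2^{k}/k^{1+o(1)}$. Theorem~\ref{main} closes that window and gives the exact proportion of frozen variables. It does not give their bound on the number of flips, or their algorithms.

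Our main tool is the local limit of a random solution. For models with a symmetry that $k$-SAT lacks, this is known up to the condensation threshold \cite{ckm}. For $k$-SAT, contraction arguments for the cavity equations were developed at high temperature or low density \cite{tal,pan,cha}, and \cite{cmr} treats positive temperature under an assumption of replica symmetry. A local convergence statement is also used in \cite{wyyz} to locate the reconstruction threshold. We obtain the limit for all $r<r^*$.

Several ideas below are borrowed. The *-core comes from \cite{art}, and flippable sets and one-paths come from \cite{mr}. Lemma~\ref{pin} is the pinning lemma of \cite{mon,rt}. In Appendix~\ref{acount} we delete a variable in order to bound a variance, as is done in \cite{oai} (see the exposition \cite{gam}). Certifying a core by a strengthened local event goes back to Riordan \cite{rio}.

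\section{The tree model}\label{stree}

Except in Section~\ref{sunfrozen}, $k$ is large. We write
\[K=k-1,\qquad d=kr,\qquad \vt=0.6^k .\]
Two variables are at distance one if they share a constraint. A set of constraints {\em forms a tree} if its incidence graph is a tree.

Let $T$ be the following random formula, rooted at a variable $o$. Each variable $v$ has two independent sets $\partial^+v,\partial^-v$ of child clauses, each of Poisson size with mean $d/2$. Each clause has $K$ child variables. A variable is either {\em off} or {\em on}. A clause is satisfied if one of its children is on. In addition, the clauses of $\partial^+v$ are satisfied if $v$ is off, and those of $\partial^-v$ are satisfied if $v$ is on. This is the local limit of $F$, if ``off'' names the value that falsifies a variable's literal in its parent clause (and means ``false'' at the root). We write $T_v$ for the subtree at $v$, and $x\in b$ means here that $x$ is a child of $b$.

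The belief propagation equations for numbers $p_v\in(0,1)$ are
\begin{equation}\label{bp}
h_v=\sum_{b\in\partial^+v}u_b-\sum_{b\in\partial^-v}u_b,\quad\text{where}\quad h_v=\ln\frac{p_v}{1-p_v},\quad u_b=-\ln(1-P_b),\quad P_b=\prod_{x\in b}p_x .
\end{equation}
If the $p_x$ are independent with law $\pi$, we denote the law of $p_v$ by $\cB\pi$. A law is {\em symmetric} if it is preserved by $p\mapsto1-p$.

\begin{lemma}\label{fix}
For $r\le r^*$, $\cB$ has exactly one symmetric fixed point $\pi$ with $\E p^2\le0.26$ and $\E|h|<\infty$. It satisfies $\E e^{4h}\le1+\vt$. There is a solution of \eqref{bp} in which $p_v$ is a fixed function of $T_v$ and has law $\pi$.
\end{lemma}

Given $T$, we assign values from the top down. The root is off with probability $p_o$. Given the value of $v$, we treat its child clauses $b$ independently: the children $x$ of $b$ are off independently with probabilities $p_x$, conditioned on $b$ being satisfied. By \eqref{bp}, the first $s$ levels can also be generated in another way. Make the variables $x$ at depth $s$ off independently with probabilities $p_x$, give the earlier variables uniform values, and condition on all clauses above depth $s$ being satisfied. We call the result the {\em tree model}. The following transfer theorem takes the place of planting.

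\begin{theorem}\label{local}
Let $r<r^*$. Then $F$ is w.h.p.\ satisfiable. For each fixed $s$, the empirical distribution of the radius-$s$ neighbourhoods of the variables of $(F,\sigma)$ converges in probability to the distribution of the first $s$ levels of the tree model.
\end{theorem}

Lemma~\ref{fix} is proved in Appendix~\ref{atree}, and Theorem~\ref{local} in Appendices~\ref{acount} and~\ref{alocal}.

\section{The *-core}\label{score}

\begin{definition}
Fix a CSP and a solution. A constraint is a {\em support} of a variable $v$ if changing $v$ alone violates it. It is an {\em $R$-support} if, in addition, its other variables lie in the set $R$. Let $\Gamma(R)$ be the set of variables that have an $R$-support. Let $C_0$ be the set of all variables and $C_{i+1}=\Gamma(C_i)$. The {\em *-core} is $C=\bigcap_iC_i$.
\end{definition}

In $k$-SAT, a clause supports $v$ when $v$ supplies its only true literal. So in the tree model the supports of an off variable $v$ are the clauses of $\partial^+v$ whose children are all off. For a family $z=(z_v)$ define
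\begin{equation}\label{rec}
(\cT z)_v=p_v\Bigl(1-\prod_{b\in\partial^+v}\bigl(1-\prod_{x\in b}z_x\bigr)\Bigr).
\end{equation}
By induction, $(\cT^ip)_o$ is the probability, given $T$, that $o$ is off and in $C_i$. These numbers decrease to a solution $w$ of $w=\cT w$. By the symmetry between off and on at the root, $\Pr(o\in C)=2\E w_o$. We define
\[\lambda(r)=2\E w_o,\qquad r_f=\inf\{r\le r^*:\lambda(r)>0\}.\]
Changing $r$ changes the law of the $p_v$, so it is not evident that $\lambda$ stays positive above $r_f$. This is part of the next lemma.

\begin{lemma}\label{thr}
We have $r_f=(1+O(k\vt))2^k\alpha_k/k$. If $r<r_f$ then $\Pr(o\in C_i)^{1/i}\to0$ as $i\to\infty$. If $r_f<r\le r^*$ then $\lambda(r)>0.95$.
\end{lemma}

Theorem~\ref{local} says nothing about $o(n)$ exceptional variables, and these could in principle unravel the whole *-core. Such unravelling travels along chains of variables that have only one support. So we look for a part of the *-core without long chains.

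\begin{definition}
An {\em $R$-one-path of length $L$} is a sequence $v_0,\dots,v_L$, with repetitions allowed, such that each $v_i$ with $i<L$ has exactly one $R$-support and $v_{i+1}$ is another variable of that support. A variable of $R$ is {\em $L$-weak} if it has no $R$-support or begins an $R$-one-path of length $L$.
\end{definition}

A {\em local rule} defines a set $R$ by deciding whether $v\in R$ from a neighbourhood of $v$ of bounded radius.

\begin{lemma}\label{robust}
Let $r_f<r\le r^*$. There is an $L$ with the following property. For every $\delta>0$ there is an $s$ such that, for every $\eps>0$, some local rule $R$ satisfies
\[\Pr(o\text{ is an $L$-weak variable of }R)<\eps,\qquad \Pr(o\in\Gamma^s(R))>\lambda(r)-\delta .\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{atree}. The only other facts that we need concern the underlying hypergraph and do not involve $\sigma$. For a set $S$ of variables, let $e(S)=\sum_a\max(|a\cap S|-1,0)$, summed over the constraints $a$.

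\begin{lemma}\label{sparse}
Take $\lfloor rn\rfloor$ independent uniform $k$-sets of variables, and let $D=2+r2^k$.
\begin{enumerate}
\item[(a)] For fixed $0<\eta\le1$, w.h.p.\ $e(S)\le(1+\eta)|S|$ for all $S$ with $|S|\le e^{-D/\eta}n$.
\item[(b)] For all $s$ and $\eps'>0$ there is an $\eps>0$ such that w.h.p.\ every set of at most $\eps n$ variables has at most $\eps'n$ variables within distance $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $|S|=j$. For a single constraint, the mean of $(n/j)^{\max(|a\cap S|-1,0)}$ is at most $1+2^kj/n$. By Markov's inequality, the expected number of violating sets of size $j$ is at most
\[(en/j)^j\,e^{r2^kj}\,(j/n)^{(1+\eta)j}=\bigl(e^{D-1}(j/n)^\eta\bigr)^j.\]
The sum over $1\le j\le e^{-D/\eta}n$ is $o(1)$.

(b) The hypergraph converges locally to a locally finite tree. So we can choose $\Delta$ such that w.h.p.\ at most $\eps'n/2$ variables have more than $\Delta$ variables within distance $2s$. If any other variable is within distance $s$ of $x$, then the $s$-ball at $x$ has size at most $\Delta$. Take $\eps=\eps'/(2\Delta)$.
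\end{proof}

\section{Unfrozen variables outside of the *-core}\label{sunfrozen}

In this section $k\ge3$, and we assume only that any two assignments violating the same constraint differ on at least three of its variables. This holds for $k$-SAT, and it is equivalent to the constraints being feasible and 1-essential in the sense of \cite{mr}. It has the following consequence.
\begin{itemize}
\item[(M)] If $a$ supports $v$, then changing any one other variable of $a$ keeps $a$ satisfied, and afterwards $a$ no longer supports $v$.
\end{itemize}

\begin{observation}\label{fliptree}
Suppose that $v\notin C_i$, and that the constraints containing a variable at distance less than $i$ from $v$ form a tree (or there are none). Then some $1$-path changes only variables at distance less than $i$ from $v$, and changes $v$ in its last step and not before.
\end{observation}

\begin{proof}
If $v$ has no support, change it. Otherwise each support $a$ of $v$ contains another variable $y\notin C_{i-1}$. Deleting $a$ can only shrink $C_{i-1}$, so by induction we can change $y$ using only the branch beyond $y$. By (M), $a$ stays satisfied and stops supporting $v$. The branches are disjoint, so we can do this for every support and then change $v$.
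\end{proof}

\begin{observation}\label{private}
Suppose that every non-empty set of constraints has a variable that lies in exactly one of them. Then no variable is $1$-frozen with respect to any solution.
\end{observation}

\begin{proof}
Use induction on the number of constraints. Let $y$ lie only in the constraint $a$. After deleting $a$, any $x\ne y$ can be changed by a $1$-path that does not use $y$. This path can be made to respect $a$: whenever we are about to change a variable that $a$ supports, we first change $y$ and use (M). It remains to change $y$ itself. If $a$ does not support $y$, this is immediate. Otherwise follow a path that changes another variable of $a$, stop as soon as a variable of $a$ has changed, and apply (M).
\end{proof}

\begin{lemma}\label{none}
Let $i\ge1$ and $\eta=1/(4k(i+1))$. Suppose that $e(S)\le(1+\eta)|S|$ for all $S$ with $|S|\le11k(i+1)(|C_i|+1)$. Then no variable is $1$-frozen.
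\end{lemma}

\begin{proof}
Fix a variable $x$ and start with $S=S_0=C_i\cup\{x\}$. While there are $t\le2i+2$ constraints, none contained in $S$, that together have fewer than $(k-1)t$ variables outside $S$, add those variables to $S$. Let $e'(S)\le e(S)$ be $k-1$ times the number of constraints contained in $S$. Each step increases $e'(S)-|S|$ by at least one and $|S|$ by at most $k(2i+2)$. After $5|S_0|$ steps we would have $|S|\le11k(i+1)|S_0|$ and $e(S)-|S|\ge4|S_0|>\eta|S|$. So the process stops earlier, and the hypothesis applies to all subsets of the final $S$.

Consider the constraints that are not contained in $S$ but contain a variable within distance $i$ of $S$. If $S$ is contracted to a point, they form a tree. Indeed, otherwise breadth-first search from $S$ finds two paths, of at most $i+1$ constraints each, whose union contains a cycle, and that union would allow another step.

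Thus each such constraint $a$ that meets $S$ has exactly one variable $v\in S$. If $a$ supports $v$, pick another variable $y$ of $a$. Since $y\notin C_i$, we can change $y$ by applying Observation~\ref{fliptree} with $a$ deleted. By (M), $a$ stays satisfied and then allows both values of $v$. These changes take place in disjoint branches outside $S$. Once they are made, $S$ is restricted only by the constraints that it contains.

Suppose that $t\ge1$ of those constraints cover a set $S'$, each variable at least twice. Then $(k-1)t\le(1+\eta)|S'|\le(1+\eta)kt/2$, which is false for $k\ge3$. So Observation~\ref{private} applies, and we can change $x$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main}(a) and~\ref{sym}]
In both cases there are constants $\rho_i$ with $\rho_i^{1/i}\to0$ such that, for each $i$, w.h.p.\ $|C_i|\le\rho_in+o(n)$. For $k$-SAT this follows from Theorem~\ref{local} and Lemma~\ref{thr}. For $\Upsilon$, Lemmas 3.3, 4.4 and 11.2(a) of \cite{mr} give it with $\rho_0=1$ and $\rho_{i+1}=1-\exp(-\alpha\rho_i^{k-1})$, where $\alpha=\alpha_kr/r_f(\Upsilon)<\alpha_k$. In that case $\rho_i\to0$ and $\rho_{i+1}\le\alpha\rho_i^{k-1}$, so the decay is doubly exponential.

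Choose $i$ with $11k(i+1)\rho_i<e^{-4Dk(i+1)}$, and apply Lemmas~\ref{sparse}(a) and~\ref{none}.
\end{proof}

\section{Frozen variables in the *-core}\label{sfrozen}

\begin{definition}
Fix a solution $\sigma$ and a set $R$ of variables. A set $S\subseteq R$ is {\em flippable} if every $R$-support of every $v\in S$ contains another variable of $S$.
\end{definition}

The following argument is from \cite{mr}.

\begin{lemma}\label{gap}
If $2q\le q'$ and no flippable set has size in $(q,q']$, then all but at most $q$ variables of $R$ are $(q'-q)$-frozen.
\end{lemma}

\begin{proof}
A union of flippable sets is flippable. Adding them one at a time, we see that the union $S^*$ of all flippable sets of size at most $q$ has size at most $q$. The variables of $R$ on which a solution differs from $\sigma$ form a flippable set. Along a $(q'-q)$-path from $\sigma$, its size cannot jump over $(q,q']$. So it stays inside $S^*$.
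\end{proof}

In \cite{mr}, flippable sets are counted in the planted model. When long one-paths are absent, the sparsity of the hypergraph is enough.

\begin{lemma}\label{flip}
Let $X$ be the set of $L$-weak variables of $R$, and let $\eta=1/(4L+2)$. Let $S$ be flippable, and suppose that $e(S')\le(1+\eta)|S'|$ for all $S'\subseteq S$. Then $S$ lies within distance $L$ of a set of at most $3|X|$ variables.
\end{lemma}

\begin{proof}
Let $Y$ be the set of variables of $S\setminus X$ with at least two $R$-supports. From each $v\in S\setminus X$ draw an arc to another variable of $S$ in one of its $R$-supports. If $v\in Y$, draw a second arc using a different $R$-support. A clause supports at most one variable, so distinct arcs use distinct clauses. A walk along arcs reaches $X\cup Y$ in fewer than $L$ steps, since otherwise it gives an $R$-one-path of length $L$ from a variable outside $X$. So it suffices to prove $|Y|\le2|X|$.

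Let $S'$ be the set of variables reachable from $Y$. Then $|S'|\le(2L+1)|Y|$, and $S'$ spans $|S'\setminus X|+|Y|$ arcs. Hence
\[|S'|-|X|+|Y|\le e(S')\le|S'|+\eta(2L+1)|Y|=|S'|+\tfrac12|Y|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Take $L$ from Lemma~\ref{robust}, and put $\zeta=e^{-D(4L+2)}$ and $\beta=\zeta/2$. Given $\delta>0$, take $s$ from the same lemma. By Lemma~\ref{sparse}(b), choose $\eps'<\zeta/2$ so that any $\eps'n$ variables have at most $\delta n$ variables within distance $s$. Then choose $\eps$ so that any $3\eps n$ variables have at most $\eps'n$ variables within distance $L$. Let $R$ be the local rule for this $\eps$.

By Theorem~\ref{local}, w.h.p.\ $R$ has at most $\eps n$ variables that are $L$-weak, and $|\Gamma^s(R)|\ge(\lambda(r)-\delta)n$. By Lemmas~\ref{sparse}(a) and~\ref{flip}, no flippable set has size in $(\eps'n,\zeta n]$. By Lemma~\ref{gap}, at most $\eps'n$ variables of $R$ fail to be $\beta n$-frozen. If a variable has a support whose other variables are $\beta n$-frozen, then it is $\beta n$-frozen too. So every variable of $\Gamma^s(R)$ at distance more than $s$ from the exceptions is $\beta n$-frozen. This gives at least $(\lambda(r)-2\delta)n$ such variables.

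On the other hand, choose $i$ with $\Pr(o\in C_i)<\lambda(r)+\delta$. By Theorem~\ref{local} and Observation~\ref{fliptree}, w.h.p.\ at least $(1-\lambda(r)-\delta)n$ variables are not $1$-frozen. Since $\delta$ is arbitrary and $\beta$ does not depend on it, both (i) and (ii) follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(c)]
Let $R$ be the set of all variables. Fix an assignment and a set $S$ of size $\alpha n$, where $2^{-k/2}\le\alpha\le1/(4k)$. Consider the event that a random clause is violated, or supports a variable of $S$ and contains no other variable of $S$. Its probability is
\[2^{-k}\bigl(1+k\alpha(1-\alpha)^K\bigr)+o(1)\ge2^{-k}\bigl(1+\tfrac34k\alpha\bigr)+o(1).\]
There are at most $\exp(\alpha n(1+\frac k2\ln2))$ choices of $S$. So the expected number of pairs consisting of a solution and a flippable set of size $\alpha n$ is at most
\[\exp\bigl(n\bigl[12\cdot2^{-k}+\alpha-\tfrac14k\alpha\ln2+o(1)\bigr]\bigr)=e^{-\Omega(n)}.\]
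Sum over the sizes and apply Lemma~\ref{gap}.
\end{proof}

\section{Further challenges}

We have not computed $k_0$, and our estimates are too wasteful for the small values of $k$ used in experiments. We also say nothing about the density $r=r_f$ itself.

Between $r^*$ and the satisfiability threshold, an interval of length less than 6, we know that most variables are frozen but we do not know the exact proportion. We expect $\lambda(r)$ to be correct up to the condensation threshold. Beyond that point Theorem~\ref{local} should fail, and a different description of a random solution will be needed.

\newpage
\begin{center}{\Large\bf Appendix}\end{center}

We use three standard facts about Poisson processes: the Mecke formula, the Poincar\'e inequality, and the formula for differentiating an expectation with respect to the intensity. See \cite{lp}.

\section{The number of solutions}\label{acount}

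We identify a clause or literal with the set of assignments that satisfy it. For $r\le r^*$ put
\[\Theta=\Theta_r=\exp\bigl(n(\ln2-(r+2)2^{-k})\bigr)\ge1 .\]
A set $A$ of assignments is {\em spread} if at most $\Theta^2/n$ ordered pairs from $A$ agree on more than $(\frac12+k^{-2})n$ variables. Subsets of spread sets are spread.

\begin{lemma}\label{spread}
Take $rn+o(n)$ random $k$-clauses, or a Poisson number of them with mean $rn$. With probability $1-e^{-\Omega(n)}$, uniformly in $r\le r^*$, the solutions form a spread set. This remains true if we omit the clauses that meet a given set of $o(n)$ variables.
\end{lemma}

\begin{proof}
Given two assignments at distance $\alpha n$, a random clause is violated by at least one of them with probability at least $2^{-k}(2-(1-\alpha)^k)$. The omitted clauses change this by $o(1)$. So the expected number of pairs of solutions at this distance is at most $\Theta^2e^{nf(\alpha)+o(n)}$, where $H$ is the entropy function and
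\[f(\alpha)=H(\alpha)-\ln2+(\ln2-6\cdot2^{-k})(1-\alpha)^k+4\cdot2^{-k}.\]
By Markov's inequality, it suffices to show that $f\le-2^{-k-1}$ on $[0,\frac12-k^{-2}]$. We use $H(\alpha)\le\alpha\ln(e/\alpha)$.

For $\alpha\le k^{-3}$ we have $1-k^{-2}\le(1-\alpha)^k\le1-\alpha(k-1/k)$. The maximum of $\alpha\ln(e/\alpha)-\alpha B$ is $e^{-B}$, so $f\le2^{-k}(2^{1/k}-6(1-k^{-2})+4)$.

For $k^{-3}\le\alpha\le k^{-1/2}$, put $y=\min(1,k\alpha)\ge k^{-2}$. Then $(1-\alpha)^k\le1-y/2$ and $H(\alpha)\le y/10$, so $f\le-y/5+4\cdot2^{-k}$.

For larger $\alpha$ we have $\ln2-H(\alpha)\ge2k^{-4}$ and $(1-\alpha)^k\le e^{-\sqrt k}$.
\end{proof}

For a set $A$ and a clause or literal $b$, define
\[N=|A|+\Theta,\qquad Q(b)=|A\setminus b|/N,\qquad \chi(b)=-\ln(1-Q(b)).\]
The {\em cost} $\chi(b)$ is the decrease in $\ln N$ when $A$ is replaced by $A\cap b$. The term $\Theta$ ensures that $\chi(b)\le n$. It also makes the next estimates valid however small $A$ is.

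Let $A$ be spread, and let $b$ be a random clause of length $s\le k$. Writing $Q(b)^2$ as a sum over pairs gives
\begin{equation}\label{Q2}
\E_bQ(b)^2\le(\tfrac14+\tfrac12k^{-2})^s+1/n\le1.01\cdot4^{-s}.
\end{equation}
In the same way, the average of $(Q(x)-Q(\bar x))^2$ over the variables $x$ is at most $2k^{-2}+1/n$. Call a literal $\ell$ {\em heavy} if $Q(\ell)>0.9$. It follows that
\begin{equation}\label{heavy}
\text{the proportion of literals that are heavy is less than }1/(2k).
\end{equation}
Finally, for any clause $b$,
\begin{equation}\label{cost}
\begin{array}{l}
\text{if $Q(b)\le0.9$, then $\chi(b)\le Q(b)+2Q(b)^2\le3Q(b)$;}\\
\text{otherwise every literal $\ell$ of $b$ is heavy and has $\chi(\ell)\ge\chi(b)$.}
\end{array}
\end{equation}
If $|A|\ge\Theta$, then \eqref{Q2}--\eqref{cost} also hold with $N=|A|$.

\begin{definition}
Fix $r<r^*$. A sequence $G$ of random formulas is {\em admissible} if its $n$th member has $n$ variables, a prescribed number $rn+o(n)$ of uniform $k$-clauses and a fixed number of uniform $K$-clauses, all independent.
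\end{definition}

\begin{lemma}\label{many}
Let $G$ be admissible, and choose a fixed number of independent uniform literals. W.h.p.\ the solutions of $G$ that satisfy these literals form a spread set of size at least $\Theta$.
\end{lemma}

\begin{proof}
We first work with a Poisson number of $k$-clauses with mean $rn$, so that each possible clause appears independently with the same intensity. Our estimates are uniform in $r\le r^*$.

A {\em $j$-system} is specified by a set $I$ of $j$ variables, a value for each of them, and an arbitrary reduction of the intensities of the clauses that meet $I$. Let $A$ be its random set of solutions with the prescribed values on $I$. Let $B_j$ be the supremum of $\E\chi(\ell)^2$ over $j$-systems and literals $\ell$ on variables outside $I$. Let $J=\lceil\ln^2n\rceil$, and note that $B_J\le n^2$.

For $j\le J$, $A$ is spread with probability $1-e^{-\Omega(n)}$. Let $b$ be an independent random clause of length $s\in\{K,k\}$. It lies entirely in $I$ with probability $o(n^{-2})$. Otherwise we use a literal outside $I$ in \eqref{cost}. With \eqref{Q2} and \eqref{heavy}, this gives
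\begin{equation}\label{onec}
\E\chi(b)^2\le10\cdot4^{-s}+k^{2-s}B_j .
\end{equation}

Now let $j<J$, and let $\ell$ be a literal on $x\notin I$. Let $A'\supseteq A$ be the solution set after deleting the clauses that contain $x$. Exactly half of $A'$ satisfies $\ell$, so $\chi(\ell)\le\ln2+Y$, where $Y$ is the total cost of passing from $A'\cap\ell$ to $A\cap\ell$. Restore the deleted clauses at independent uniform times in $[0,1]$. At every time we have a $(j+1)$-system. Only clauses of the form $\bar\ell\vee b$ have a cost. Their intensity is at most $d/2$ times the uniform law on the $K$-clauses $b$ that avoid $x$. Split $Y$ into a martingale and its compensator. If $Z$ bounds $\E\chi(b)^2$ at all times, then the second moments of these two parts are at most $(d/2)Z$ and $(d/2)^2Z$. So \eqref{onec} gives
\[B_j\le1+(2d+d^2)\bigl(11\cdot4^{-K}+2k^{2-K}B_{j+1}\bigr)\le50k^2+\tfrac12B_{j+1}.\]
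Hence $B_j\le101k^2$ for each fixed $j$ and all large $n$.

Take $I=\emptyset$ and let $b$ be a random $k$-clause. By \eqref{Q2}--\eqref{cost},
\[\E[\chi(b)-Q(b)]\le2.02\cdot4^{-k}+k^{-K}\sqrt{B_0}+o(1)\le2.1\cdot4^{-k}.\]
Since $\E_bQ(b)=2^{-k}|A|/N$, we obtain
\[\frac1n\frac{d}{dr}\E\ln N=-\E\chi(b)-2^{-k}\,\E\frac{\Theta}{N}=-2^{-k}-\E[\chi(b)-Q(b)]\ge-2^{-k}-2.1\cdot4^{-k}.\]
Integrating from $0$ gives $\E\ln N\ge\ln\Theta+(2-2.1\ln2)2^{-k}n\ge\ln\Theta+0.54\cdot2^{-k}n$. The Poincar\'e inequality and \eqref{onec} give $\Var(\ln N)\le rn\,\E\chi(b)^2=O(n)$. Imposing a fixed number of literals on distinct variables has bounded expected cost, by the bounds on the $B_j$. So w.h.p.\ at least $\Theta_r\exp(0.4\cdot2^{-k}n)$ solutions satisfy these literals.

Apply this at the density $r'=\min(r+0.1,r^*)$. W.h.p.\ the Poisson formula at density $r'$ can be taken to contain the $k$-clauses of $G$, and each $K$-clause of $G$ is implied by its first literal. Since $\Theta_{r'}\exp(0.4\cdot2^{-k}n)\ge\Theta_r$, the bound on the size follows. The set is spread by Lemma~\ref{spread}.
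\end{proof}

\section{The transfer theorem}\label{alocal}

Fix $r<r^*$. For an admissible $G$, let $\mu$ be the uniform measure on its solutions, and let $\ell$ be a uniformly random literal, on the variable $x$. We will use the following decomposition.

W.h.p.\ $x$ lies in no $K$-clause. The numbers of clauses containing $\ell$ and $\bar\ell$ are asymptotically Poisson with mean $d/2$; condition on both. Let $G_0$ consist of the clauses avoiding $x$, viewed as a formula on $n-1$ variables. Let $\bar\ell\vee b_1,\dots,\bar\ell\vee b_m$ be the clauses containing $\bar\ell$, and put $G_i=G_0\wedge b_1\wedge\dots\wedge b_i$. Each $G_i$ is admissible, and $b_i$ is a uniform $K$-clause independent of $G_{i-1}$. The solutions of $G$ that satisfy $\ell$ correspond to the solutions of $G_m$.

We only take expectations of bounded quantities. So we may let $n\to\infty$ before averaging over $m$, and we may ignore events of probability $o(1)$.

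\begin{lemma}\label{tight}
For every admissible $G$ and every $t>0$, $\limsup_n\E\min(t,-\ln\mu(\ell))\le8k$.
\end{lemma}

\begin{proof}
Let $B\le t$ be the supremum of the left side over admissible $G$. We have $-\ln\mu(\ell)\le\ln2+\sum_i-\ln\mu_{G_{i-1}}(b_i)$. By Lemma~\ref{many}, we may apply \eqref{Q2}--\eqref{cost} to each term with $N=|A|$. This gives $B\le\ln2+\frac d2(3\cdot2^{-K}+k^{1-K}B)\le4k+B/2$.
\end{proof}

Fix $t_0$. Let $U$ be a list of $t$ independent uniform variables, where $t$ is uniform in $\{1,\dots,t_0\}$. We call a value $\tau$ of $\sigma_U$ a {\em state}.

\begin{lemma}\label{pin}
Let $\mu$ be any measure on assignments, and let $x_1,\dots,x_s$ be independent uniform variables. Given $\sigma_U$, the total variation distance between the law of $(\sigma_{x_1},\dots,\sigma_{x_s})$ and the product of its marginals has mean at most $s/\sqrt{t_0}$.
\end{lemma}

\begin{proof}
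Let $e_t$ be the mean entropy of a random variable of the formula given the values of $t$ random variables. It decreases with $t$ and lies in $[0,\ln2]$. For given $t$, the mean relative entropy between the two laws is $\sum_{i<s}(e_t-e_{t+i})$. Its average over $t$ is at most $s^2/t_0$. Apply Pinsker's inequality.
\end{proof}

\begin{lemma}\label{rs}
Let $G$ be admissible, and let $x_1,\dots,x_s$ be independent uniform variables, where $s$ is fixed. The total variation distance between the law of $(\sigma_{x_1},\dots,\sigma_{x_s})$ under $\mu$ and the product of its marginals tends to $0$ in probability.
\end{lemma}

\begin{proof}
Let $\rho$ be the law of $\sigma_U$, and let $\av{\cdot}$ denote an average over independent states $\tau,\tau'$ drawn from $\rho$. For laws on states, put $\cH(\rho,\rho')=\|\sqrt\rho-\sqrt{\rho'}\|_2^2$. For a function $g\ge0$ of the state, put
\[\rho_g=g\rho/\av g,\qquad \cD(g)=\Var_\rho(\sqrt g)/\av g .\]
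With $y=\av{\sqrt g}/\sqrt{\av g}$ we have $\cH(\rho_g,\rho)=2(1-y)$ and $\cD(g)=1-y^2$. So $\cD(g)\le\cH(\rho_g,\rho)\le2\cD(g)$. For a clause or literal $b$, let $g_b(\tau)=\mu(b\mid\sigma_U=\tau)$. Then $\rho_b:=\rho_{g_b}$ is the law of the state given $b$. Define
\[V=\sup_G\limsup_n\E\,\cH(\rho_\ell,\rho),\]
the supremum being over admissible $G$. We show that $V\to0$ as $t_0\to\infty$.

By Lemma~\ref{many}, w.h.p.\ the solutions in each of the states form a spread set of size at least $\Theta$. So by \eqref{Q2}, for every $\tau$ and a random $K$-clause $b$,
\begin{equation}\label{state}
\E_\ell(1-g_\ell(\tau))^2\le0.26,\qquad \E_b(1-g_b(\tau))^2\le1.01\cdot4^{-K}.
\end{equation}
Let $\xi=\sqrt{\rho_b}-\sqrt\rho$ be the effect of adding $b$.

\medskip\noindent{\em The size of $\xi$.} Up to an event of probability $o(1)$, the literals $\ell_1,\dots,\ell_K$ of $b$ are independent. Put $f_j=g_{\ell_j}$ and $\tilde g=1-\prod_j(1-f_j)$. Lemma~\ref{pin} gives $\E\av{|g_b-\tilde g|}\le K/\sqrt{t_0}+o(1)$. Moreover,
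\[\cH(\rho_b,\rho_{\tilde g})\le\|\rho_b-\rho_{\tilde g}\|_1\le2\av{|g_b-\tilde g|}/\mu(\ell_1).\]
So by Lemma~\ref{tight}, $\limsup_n\E\cH(\rho_b,\rho_{\tilde g})\le\eps(t_0)$, where $\eps(t_0)\to0$ and $\eps(t_0)$ does not depend on $G$.

As a function of $f_j$, we have $\tilde g=1-Y_j+Y_jf_j\ge f_j$, where $Y_j$ is the product of the other factors. So replacing $f_j(\tau)$ by $f_j(\tau')$ changes $\sqrt{\tilde g}$ by at most $Y_j|\sqrt{f_j(\tau)}-\sqrt{f_j(\tau')}|$. Make these replacements one at a time, and use $\av{\tilde g}\ge\av{f_j}$. This yields
\[\cD(\tilde g)\le K\sum_{j=1}^K\frac{\bigl\langle Y_j^2\bigl(\sqrt{f_j(\tau)}-\sqrt{f_j(\tau')}\bigr)^2\bigr\rangle}{2\av{f_j}},\]
where each factor of $Y_j$ is evaluated at $\tau$ or at $\tau'$. For fixed $\tau,\tau',\ell_j$, the mean of $Y_j^2$ is at most $0.26^{K-1}$ by \eqref{state}. Therefore
\begin{equation}\label{size}
\limsup_n\E\|\xi\|^2\le v:=4K^2\,0.26^{K-1}V+2\eps(t_0).
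\end{equation}

\medskip\noindent{\em The mean of $\xi$.} Write $g=g_b$ and $y=\sqrt{g/\av g}$, so that $\xi=(y-1)\sqrt\rho$. The signs of $b$ are uniform, so $\E_bg(\tau)=1-2^{-K}$ for every $\tau$. Hence $\E_b(g-\av g)=0$. Also
\[y-1-\tfrac12(g-\av g)=(y-1)\Bigl(1-\tfrac12\sqrt{g\av g}-\tfrac12\av g\Bigr),\]
and the last factor lies between $0$ and $(1-g)+\av{1-g}$. Applying Cauchy--Schwarz and \eqref{state} in each state gives
\begin{equation}\label{drift}
\|\E_b\xi\|^2\le5\cdot4^{-K}\,\E_b\|\xi\|^2 .
\end{equation}

\medskip\noindent{\em Summing the increments.} W.h.p.\ $x\notin U$. Let $\rho^i$ be the law of the state in $G_i$, so that $\rho^m=\rho_\ell$. Split each increment $\sqrt{\rho^i}-\sqrt{\rho^{i-1}}$ into its conditional mean and a martingale difference. By \eqref{size} and \eqref{drift}, for fixed $m$,
\[\limsup_n\E\cH(\rho^m,\rho^0)\le(2m+10m^24^{-K})v .\]
The Poisson average of the right side is at most $k2^kv$. The same bound holds for $\rho_{\bar\ell}$, with the same $\rho^0$. Since $\rho$ is a mixture of $\rho_\ell$ and $\rho_{\bar\ell}$, and $\cH$ is convex,
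\[\cH(\rho_\ell,\rho)\le\cH(\rho_\ell,\rho_{\bar\ell})\le2\cH(\rho_\ell,\rho^0)+2\cH(\rho_{\bar\ell},\rho^0).\]
Thus $V\le4k2^kv\le V/2+8k2^k\eps(t_0)$, because $2\cdot0.26<1$. So $V\to0$ as $t_0\to\infty$.

Finally, $\av{|g_\ell-\mu(\ell)|}\le\|\rho_\ell-\rho\|_1\le2\sqrt{\cH(\rho_\ell,\rho)}$. With Lemma~\ref{pin}, the distance in the statement has mean at most $s/\sqrt{t_0}+2s\sqrt V+o(1)$. Let $t_0\to\infty$.
\end{proof}

Suppose that we explore the neighbourhoods, of a fixed radius, of a fixed number of random variables. W.h.p.\ they are disjoint trees, and they converge in law to independent truncated copies of $T$. Delete their clauses and their interior variables. Given the exploration, the remaining formula $G'$ is admissible, and the boundary variables play the role of uniformly random variables of $G'$.

The measure $\mu_G$ is obtained from $\mu_{G'}$ by giving the interior variables uniform values and conditioning on the deleted clauses. By Lemma~\ref{rs}, the boundary variables are asymptotically independent under $\mu_{G'}$, jointly with any fixed number of further random variables. By Lemma~\ref{tight}, their marginals are bounded away from 0 and 1 in probability. So the probability of the event that we condition on is bounded away from 0 in probability. Hence, with an error that tends to 0 in probability,
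\begin{itemize}
\item[($\ast$)] the law of these variables under $\mu_G$ can be computed as if they were exactly independent under $\mu_{G'}$.
\end{itemize}
Let $\hat\pi_G$ be the empirical distribution of $q_\ell=\mu_G(\ell\text{ is false})$ over all literals $\ell$.

\begin{lemma}\label{marg}
For admissible $G$, $\hat\pi_G$ converges weakly to $\pi$, in probability.
\end{lemma}

\begin{proof}
Let $\ell_1,\ell_2,\ell_1',\ell_2'$ be independent uniform literals, and let $f$ be continuous on $[0,1]$. By exchangeability,
\[\E\bigl[(f(q_{\ell_1})-f(q_{\ell_1'}))(f(q_{\ell_2})-f(q_{\ell_2'}))\bigr]=0.\]
Explore to radius one from the variables of $\ell_1$ and $\ell_2$. By ($\ast$), given $G'$ the four numbers are asymptotically independent. The first two have law $\cB\hat\pi_{G'}$ and the last two have law $\hat\pi_{G'}$. Also by ($\ast$), the marginal of a random literal is asymptotically the same in $G$ and $G'$, so $\hat\pi_G$ and $\hat\pi_{G'}$ are asymptotically equal.

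Let $\hat\pi$ be a subsequential limit in distribution of these random measures. It is symmetric. It has $\int p^2\,d\hat\pi\le0.26$ by \eqref{Q2}, and almost surely $\int|h|\,d\hat\pi<\infty$ by Lemma~\ref{tight}. In particular it is supported on $(0,1)$, where $\cB$ is weakly continuous. The identity above becomes $\E(\int f\,d\cB\hat\pi-\int f\,d\hat\pi)^2=0$. So $\hat\pi$ is almost surely a fixed point of $\cB$, and $\hat\pi=\pi$ by Lemma~\ref{fix}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Satisfiability follows from Lemma~\ref{many}. Explore to radius $s$ from two random variables. By Lemma~\ref{marg}, the marginals of the boundary variables in $G'$ are asymptotically independent with law $\pi$, and independent of the two trees. By ($\ast$) and the second description of the tree model, the two assigned neighbourhoods converge to independent copies of that model. Chebyshev's inequality completes the proof.
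\end{proof}

\section{Analysis of the *-core on the tree}\label{atree}

Throughout, $d\le k2^k$. Let $\cP$ be the convex set of symmetric laws with $\E e^{4h}\le2$. Such a law has $\E h^2\le1/8$, and so $\E p^2\le0.26$, since $|p-\frac12|\le|h|/4$. Let $P$ be a product of $K$ or $K-1$ independent variables with laws in $\cP$. Using one factor to bound $1/(1-P)$ by $1+e^{h}$, and the others to bound $P$, we get
\begin{equation}\label{kappa}
\E\frac{P^2}{(1-P)^4}\le\kappa:=24\cdot0.26^{K-2},\qquad\text{and}\qquad k^{10}2^k\kappa\le\vt .
\end{equation}

\subsection{The fixed point: Proof of Lemma~\ref{fix}}

If the children have a law in $\cP$, then
\[\E e^{4h_v}=\exp\bigl(d\,\E(\cosh4u_b-1)\bigr)\le e^{8d\kappa}\le1+\vt,\]
because $\cosh4u_b-1\le8P_b^2/(1-P_b)^4$. So $\cB$ preserves $\cP$.

For a child $x$ of $b$, we have $0\le\partial u_b/\partial h_x\le\prod_{y\in b,\,y\ne x}p_y$. Couple two symmetric laws that have $\E p^2\le0.26$ and $\E h^2<\infty$, and change the children of $b$ one at a time. This gives
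\[\E(h_v-h_v')^2=d\,\E(u_b-u_b')^2\le dK^2\,0.26^{K-1}\,\E(h-h')^2\le\tfrac14\E(h-h')^2 .\]
So if we start \eqref{bp} from $h=0$ at depth $i$ and let $i\to\infty$, the values converge in $L^2$ to the required solution. The same inequality gives uniqueness among laws with $\E h^2<\infty$. Finally, $u_b\le\ln(1+e^{h_x})$ for each of two independent children $x$. So a fixed point with $\E|h|<\infty$ has $\E h^2=d\,\E u_b^2<\infty$. \qed

\subsection{One step of the recursion}

Suppose that the children carry independent pairs $(p,z)$ with a common law, where $0\le z\le p$ and the law of $p$ is in $\cP$. Put
\[m=\E z,\qquad\Lambda=\tfrac d2m^K,\qquad Z_b=\prod_{x\in b}z_x,\qquad c=\prod_{b\in\partial^+v}(1-Z_b),\]
so that $(\cT z)_v=p_v(1-c)$. The Poisson product formula gives $\E c=e^{-\Lambda}$ and
\[\E ce^{h_v}=\exp\Bigl(-\Lambda+\frac d2\E\frac{P_b(P_b-Z_b)}{1-P_b}\Bigr),\qquad
\E ce^{-h_v}=\exp\Bigl(-\Lambda+\frac d2\E\Bigl[Z_bP_b+\frac{P_b^2}{1-P_b}\Bigr]\Bigr).\]
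By Cauchy--Schwarz, $\E cp_v\ge(\E c)^2/\E c(1+e^{-h_v})$, and there is a similar bound for $\E c(1-p_v)$. With \eqref{kappa} we obtain
\begin{equation}\label{step}
\E ce^{h_v}=(1+O(\vt))e^{-\Lambda},\qquad \E cp_v=(\tfrac12+O(\vt))e^{-\Lambda},\qquad 2\E\cT z=1-(1+O(\vt))e^{-\Lambda}.
\end{equation}
Also $\E\cT z\le\E(1-c)\le\Lambda$. It follows that
\begin{equation}\label{big}
\text{if }0<\E z\le\E\cT z,\text{ then }m>0.476\text{ and }\Lambda>3 .
\end{equation}
Indeed, $m\le0.476$ would give $\Lambda\le k2^k0.476^{K-1}m<m$, and by \eqref{step}, $\Lambda\le3$ would give $m\le0.476$.

For $t<1$, the iterates of $t\cT$ starting from $p$ decrease to a fixed point $w^{[t]}\le w$. Call $r$ {\em supercritical} if $\E w^{[t]}>0$ for some $t<1$.

Put $\Lambda_0=d2^{-k}$, so that $\Lambda=\Lambda_0(2m)^K$. If $\lambda(r)>0$, then \eqref{step} and \eqref{big}, applied to $w$, give $\Lambda\le(1+O(k\vt))\Lambda_0(1-e^{-\Lambda})^K$. Hence
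\begin{equation}\label{low}
\lambda(r)>0\quad\text{implies}\quad\Lambda_0\ge(1-O(k\vt))\alpha_k .
\end{equation}
Conversely, let $x\ge1$ attain the infimum that defines $\alpha_k$, and let $t=1-\vt$. By \eqref{step}, if one iterate of $t\cT$ has $\Lambda\ge x$, then the next has $\Lambda\ge(1-O(k\vt))\Lambda_0x/\alpha_k$. The first has $\Lambda=\Lambda_0$, and $\alpha_k\ge x$. So for a suitable absolute constant $B$,
\begin{equation}\label{up}
\Lambda_0\ge(1+Bk\vt)\alpha_k\quad\text{implies that $r$ is supercritical.}
\end{equation}

The remaining arguments use the following functions, for $0\le\theta\le1$:
\[\gamma_\theta(p)=\frac1{1-\theta p},\qquad \psi_\theta(h)=p\gamma_\theta(p)=\frac1{1-\theta+e^{-h}} .\]
The function $\psi_\theta$ is increasing, it satisfies $p\le\psi_\theta\le e^h$, and $|\psi_\theta'|,|\psi_\theta''|\le e^h$.

Suppose that a clause has one child with $p$-value $x$, and that the $p$-values of its other children have product $P'$. Write $u_x=-\ln(1-xP')$. Then $u_x''=(u_x')^2\le P'^2/(1-P')^2$, and
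\begin{equation}\label{mob}
\psi_\theta(h+u_x)=\psi_\theta(h)\,\gamma_{\theta'}(x),\qquad\text{where }\theta'=P'e^{-h}\psi_\theta(h)\in[0,1].
\end{equation}

\subsection{Increasing the density: Proof of Lemma~\ref{thr}}

\begin{lemma}\label{mono}
If $\lambda(r)>0$ and $r<r'\le r^*$, then $r'$ is supercritical.
\end{lemma}

\begin{proof}
By \eqref{up} we may assume that $d'=kr'\le2^{k+1}\ln k$. Let $\delta=d'-d$, and let $\pi,\pi'$ be the two fixed points.

We use two differentiation formulas for a function $f$ of the pair $(h,c)$ at the parent. If the intensity varies and the law of the children is fixed, then
\begin{equation}\label{R1}
\frac{\partial}{\partial d}\E f=\tfrac12\E\bigl[f(h+u_b,c(1-Z_b))+f(h-u_b,c)-2f(h,c)\bigr],
\end{equation}
where $b$ is an independent new clause. If the intensity is $d'$ and the children have law $\nu+s(\nu'-\nu)$, then
\begin{equation}\label{R2}
\frac{\partial}{\partial s}\E f=\frac{d'K}2\int\E\bigl[f(h+u_x,c(1-zZ'))+f(h-u_x,c)\bigr]\,(\nu'-\nu)(dx,dz),
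\end{equation}
where $(P',Z')$ is the coordinatewise product of $K-1$ independent child pairs.

\medskip\noindent{\em The change in $\pi$.} Let $\omega$ be the supremum of $|\int g\,d(\pi'-\pi)|$ over functions $g$ on $[0,1]$ with $|g''|\le1$. Both laws have mean $\frac12$, so we may take $g(\frac12)=g'(\frac12)=0$. Then $f(h)=g(p)$ has $|f'|,|f''|\le1$. We pass from $\pi$ to $\pi'$ by first raising the intensity and then changing the law of the children. By \eqref{R1} and \eqref{kappa}, the first stage changes $\E f$ by at most $\delta\kappa$. In the second stage, the integrand of \eqref{R2} has second derivative at most $4\kappa$ in absolute value. So $\omega\le\delta\kappa+2d'K\kappa\omega$, which gives $\omega\le2\delta\kappa$.

\medskip\noindent{\em A comparison.} Let $\nu$ be the law of $(p,w)$ at density $r$, and let $m=\E w$. Let $\nu'$ be a law of pairs $0\le z\le p$ with first marginal $\pi'$. Say that $\nu'$ {\em dominates} $\nu$ if $\int z\gamma_\theta(p)\,d(\nu'-\nu)\ge0$ for all $\theta$. We claim that one step of $t\cT$ at density $r'$ preserves this property, for a suitable $t<1$.

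Write $\psi=\psi_\theta$ and $f(h,c)=\psi(h)(1-c)$, so that $\E f=\E[(\cT z)\gamma_\theta(p)]$. Use the same two stages. In the first, the quantity in brackets in \eqref{R1} is
\[(1-c)\bigl[\psi(h+u_b)+\psi(h-u_b)-2\psi(h)\bigr]+cZ_b\psi(h+u_b).\]
The first term is at least $-u_b^2e^{h+u_b}$, so its mean is at least $-2\kappa$. Throughout this stage $\Lambda\le2\ln k$, and $m^K>6/d$ by \eqref{big}. So by \eqref{step} the second term has mean at least $m^Kk^{-2}/3\ge2^{-k}k^{-2}/\ln k$.

In the second stage, the integrand of \eqref{R2} is
\[z\,\E[cZ'\psi(h+u_x)]+g(x),\qquad\text{where } g(x)=\E\bigl[(1-c)(\psi(h+u_x)+\psi(h-u_x))\bigr].\]
By \eqref{mob}, the first term is a non-negative mixture of the functions $z\gamma_{\theta'}(x)$. Its integral against $\nu'-\nu$ is therefore non-negative. By \eqref{kappa}, $|g''|\le8\kappa$, so $g$ causes a loss of at most $4d'K\kappa\omega\le\delta\kappa$.

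In total, $\E f$ increases by at least $2\eta$, where $\eta=\frac12\delta2^{-k}k^{-3}<1$. Since $\E f\le\E e^h\le2$, the claim holds with $t=1-\eta$.

\medskip\noindent{\em The initial condition.} The law of $(p,p)$ at density $r'$ dominates $\nu$. Indeed, under either $\pi$ or $\pi'$, symmetry and Taylor's theorem give
\[|\E\psi(h)-\psi(0)|\le\tfrac12\E h^2e^{|h|}\le\E(\cosh4h-1)\le\vt.\]
On the other hand, at density $r$ we have $\E w\gamma_\theta(p)=\E\psi(h)-\E c\psi(h)\le\E\psi(h)-k^{-2}/3$.

So all iterates of $t\cT$ at density $r'$ dominate $\nu$. Taking $\theta=0$ gives $\E w^{[t]}\ge m>0$.
\end{proof}

The estimate for $r_f$ in Lemma~\ref{thr} follows from \eqref{low} and \eqref{up}. By Lemma~\ref{mono}, every $r\in(r_f,r^*]$ is supercritical, and then $\lambda(r)>0.95$ by \eqref{big}. For $r<r_f$, the means $m_i=\E(\cT^ip)_o$ tend to $0$ and satisfy $m_{i+1}\le\frac d2m_i^K$. So they decay doubly exponentially. This proves Lemma~\ref{thr}. \qed

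\subsection{One-paths die out}

From now on $r_f<r\le r^*$. Every family $(z_v)$ that we consider is a fixed function of $T_v$. For families $0\le z,z'\le p$, define a positive linear operator by
\[(A_{z,z'}y)_v=p_v\sum_{b\in\partial^+v}\ \prod_{b'\in\partial^+v\setminus\{b\}}\Bigl(1-\prod_{x\in b'}z'_x\Bigr)\sum_{x\in b}y_x\prod_{x'\in b\setminus\{x\}}z_{x'} .\]
Thus $A_{z,z}$ is the derivative of $\cT$ at $z$. Let $\cK$ be the cone of mixtures of the $\gamma_\theta$ with respect to finite measures. The Mecke formula gives $\E[\gamma(p)Ay]=\E[(A^*\gamma)(p)\,y]$ for $A=A_{z,z'}$, where
\begin{equation}\label{adj}
(A^*\gamma_\theta)(x)=\tfrac{dK}2\,\E\bigl[c\,Z'\,\psi_\theta(h+u_x)\bigr].
\end{equation}
Here $(h,c)$ is computed at a parent using $z'$, and $(P',Z')$ is an independent product of $K-1$ copies of $(p,z)$. By \eqref{mob}, $A^*$ preserves $\cK$.

Put $\phi=\gamma_1=1/(1-p)$, and $\|y\|=\E[\phi(p)y]$ for $y\ge0$. Note that $\|p\|=\E e^h\le1+\vt$. Every $\gamma\in\cK$ satisfies $\gamma(0)\le\gamma\le\gamma(0)\phi$. Hence
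\begin{equation}\label{norm}
(A^{*j}\phi)(0)\,\E y\le\|A^jy\|\le(A^{*j}\phi)(0)\,\|y\| .
\end{equation}
The same holds for averages of such operators.

\begin{lemma}\label{sub}
$\|A_{w,w}^jw\|\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Choose $t<1$ such that $w'=w^{[t]}$ has positive mean. Put $\Delta=w-w'\ge0$ and $z^s=w'+s\Delta$. Let $m_s,\Lambda_s,c_s,Z'_s$ refer to $z^s$. By \eqref{big}, $m_s>0.476$ and $\Lambda_s>3$. Let $A_s=A_{z^s,z^s}$ and $\bar A=\int_0^1A_s\,ds$. Then
\begin{equation}\label{delta}
\Delta=\bar A\Delta+(1-t)\cT w' .
\end{equation}
Iterating gives $(1-t)\sum_j\|\bar A^j\cT w'\|\le\|\Delta\|<\infty$. By \eqref{norm}, $(\bar A^{*j}\phi)(0)\to0$.

It now suffices to show that $A_s^*\gamma$ is pointwise non-increasing in $s$, for all $\gamma\in\cK$. For then $A_1^{*j}\phi\le\bar A^{*j}\phi$ by induction on $j$, and \eqref{norm} completes the proof.

We first show that $\|\Delta\|\le3\E\Delta$. By \eqref{adj}, \eqref{kappa} and \eqref{step},
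\[A_s^*\phi\le\tfrac{dK}2(1+O(\vt))e^{-\Lambda_s}(m_s^{K-1}+\kappa),\qquad A_s^*1\ge\tfrac{dK}2(\tfrac12-O(\vt))e^{-\Lambda_s}m_s^{K-1}.\]
Since $m_s^{K-1}>6/d$, we have $\kappa\le\vt m_s^{K-1}$. So $A_s^*\phi\le3A_s^*1$. Also $\|\cT w'\|\le1+\vt\le3\E\cT w'$. Applying these two bounds in \eqref{delta} gives $\|\Delta\|\le3\E\Delta$.

Fix $\theta$ and $x$, and let $I(s)=\E[c_sZ_s'\psi_\theta(h+u_x)]$. The derivative $I'(s)$ has two parts. To differentiate $c_s$, use the Mecke formula. The extra clause lies in $\partial^+$, so it increases $h$ and hence $\psi_\theta$. This part is therefore at most
\[-\tfrac d2Km_s^{K-1}\,\E\Delta\cdot I(s)=-K\Lambda_s\frac{\E\Delta}{m_s}I(s).\]
To differentiate one of the $K-1$ factors of $Z_s'$, condition on the corresponding child. By \eqref{mob}, $I(s)=\E[z^s\gamma(p)]$ for some $\gamma\in\cK$. The contribution of that factor is
\[\E[\Delta\gamma(p)]\le\gamma(0)\|\Delta\|\le\frac{I(s)}{m_s}\cdot3\E\Delta .\]
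Since $\Lambda_s>3$, we conclude that $I'(s)\le0$.
\end{proof}

\subsection{Removing long one-paths: Proof of Lemma~\ref{robust}}

We only look at variables that can be reached from $o$ by repeatedly passing from a variable to another variable of one of its supports. Each such step goes down the tree and ends at an off variable. Membership of $v$ in each set $R$ below depends only on what can be reached from $v$ in this way. Let $z^R_v$ be the probability, given $T_v$, that $v$ is off and in $R$ in the tree model on $T_v$. Then $z^C=w$ and $\Pr(o\in R)=2\E z^R$. The tree is locally finite, so $C=\Gamma(C)$.

By Lemma~\ref{sub}, we can fix $j$ with $\|A_{w,w}^jw\|<\frac12\E w$. If $z\le w$ and $\E(w-z)\to0$, then $A_{w,z}^jw\to A_{w,w}^jw$ in probability. These variables are dominated by $A_{w,0}^jw$, which has finite norm. So there is a $\delta_0>0$ such that $\|A_{w,z}^jw\|\le\frac12\E w$ whenever $z\le w$ and $\E(w-z)\le\delta_0$. For such $z$, \eqref{norm} gives $(A_{w,z}^{*j}\phi)(0)\le\frac12$, and therefore
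\begin{equation}\label{decay}
\E A_{w,z}^{ij}w\le2^{-i}\|w\|\le2^{1-i}\qquad\text{for all }i.
\end{equation}
Choose $i_0$ with $2^{1-i_0}\le\delta_0$, and put $L=i_0j$.

For $R\subseteq C$, a {\em $(C,R)$-path of length $s$} is a sequence $v_0,b_0,v_1,\dots,b_{s-1},v_s$ such that, for each $i<s$:
\begin{itemize}
\item $b_i$ is a $C$-support of $v_i$, and $v_{i+1}$ is another variable of $b_i$;
\item $v_i$ has no $R$-support other than possibly $b_i$.
\end{itemize}
Given $T$, the expected number of these paths that start at $o$, with $o$ off, is $(A_{w,z^R}^sw)_o$.

Let $R_0=C$. Let $R_{i+1}$ be the set of variables of $C$ that begin no $(C,R_i)$-path of length $L$. A smaller set $R$ allows more paths, so the $R_i$ decrease. If $\E(w-z^{R_i})\le\delta_0$, then \eqref{decay} gives $\E(w-z^{R_{i+1}})\le\delta_0$. So $R=\bigcap_iR_i$ satisfies $\E(w-z^R)\le\delta_0$. By local finiteness, $R$ is exactly the set of variables of $C$ that begin no $(C,R)$-path of length $L$.

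No variable $v\in R$ is $L$-weak. First, an $R$-one-path is a $(C,R)$-path, so $v$ begins none of length $L$. Second, suppose that $v$ has no $R$-support. Then some $C$-support of $v$ contains another variable that lies in $C\setminus R$. That variable begins a $(C,R)$-path of length $L$, and hence so does $v$, which is a contradiction.

In particular, $R\subseteq\Gamma(R)\subseteq\Gamma^2(R)\subseteq\dots\subseteq C$. For $s\ge1$, a variable of $C\setminus\Gamma^s(R)$ has no $R$-support, and it has a $C$-support with another variable in $C\setminus\Gamma^{s-1}(R)$. By induction, it begins a $(C,R)$-path of length $s$. So by \eqref{decay} we can choose $s$ with $\Pr(o\in\Gamma^s(R))>\lambda(r)-\delta$.

It remains to replace $R$ by a local rule. Let $R_{i,N}$ be defined in the same way as $R_i$, with $C_N$ in place of $C$. This is a local rule. By local finiteness, any given variable lies in $R_{i,N}$ for large $N$ exactly when it lies in $R_i$, and lies in $R_i$ for large $i$ exactly when it lies in $R$. Each of the two events in the lemma depends on the membership of finitely many variables. So their probabilities for $R_{i,N}$ converge to their probabilities for $R$, as $N\to\infty$ and then $i\to\infty$. \qed

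\end{document}
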